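\documentclass[11pt,oneside,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\frn{{\mathfrak n}}
\newcommand\frg{{\mathfrak g}}
\newcommand\cK{{\mathcal K}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Laplacian flow of almost flat closed $\mathrm{G}_2$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a universal $\varepsilon>0$ such that the Laplacian flow of any closed $G_2$-structure with $|\Rm|\diam^2\le\varepsilon$ on a compact manifold exists for all positive times. Its curvature is $O(1/t)$ and, up to diffeomorphisms, it is asymptotic to a left invariant solution on a nilpotent Lie group. No symmetry and no bound on the injectivity radius are assumed. This gives open sets of immortal solutions on compact manifolds without torsion-free $G_2$-structures. The main step is a sharp uniform bound for the growth of the metric along all left invariant solutions on nilpotent Lie groups.
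\end{abstract}
\maketitle

\section{Introduction}

A $3$-form $\varphi$ on a $7$-manifold $M$ is called positive, or a $G_2$-structure, if near every point there is a coframe in which it equals
$$
\varphi_0=e^{123}+e^{145}+e^{167}+e^{246}-e^{257}-e^{347}-e^{356}.
$$
Declaring this coframe oriented and orthonormal defines a metric $g_\varphi$ and an orientation. We are concerned with {\em closed} $G_2$-structures, those with $d\varphi=0$. If $\varphi$ is also coclosed, it is {\em torsion-free} and $g_\varphi$ has holonomy in $G_2$.

Bryant \cite{Br} proposed to deform closed $G_2$-structures by the {\em Laplacian flow}
$$
\partial_t\varphi=\Delta_\varphi\varphi .
$$
On a compact manifold it has a unique solution for a short time \cite{BX,LW1}. The central problem is to decide when the solution is immortal, that is, defined for all $t\ge0$, and what it does as $t\to\infty$.

Two kinds of answers are available. The first is that torsion-free structures are dynamically stable, as proved by Lotay and Wei \cite{LW2}; see \cite{LL} for a recent $C^0$ version. The second concerns initial data with symmetry or of a special form. Fern\'andez, Fino and Manero \cite{FFM} found immortal solutions on four nilpotent Lie groups, whose curvature tends to zero. Further homogeneous solutions and solitons were studied by Lauret \cite{La2} and Nicolini \cite{Ni}, and other reductions of the flow in \cite{FY,HWY,LaLo,FR}. These results do not say whether the behaviour found in \cite{FFM} survives a perturbation that destroys the symmetry. We know of no earlier example of an open set of immortal solutions on a compact manifold without torsion-free $G_2$-structures.

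In this paper we show that the picture of \cite{FFM} holds under a single Riemannian hypothesis. In Theorem \ref{main} we prove that there is a universal $\varepsilon>0$ such that, if $M$ is compact and
$$
\max|\Rm(g_\varphi)|\cdot\diam(M,g_\varphi)^2\le\varepsilon,
$$
then the flow of $\varphi$ is immortal, satisfies $|\Rm|\le C/t$, and is asymptotic up to diffeomorphisms to a locally left invariant solution. Either it converges to a flat structure, or its scalar curvature is comparable to $-1/t$ and its volume tends to infinity. The second alternative occurs on an open set of initial data on every compact quotient of each of the eleven nonabelian groups classified by Conti and Fern\'andez \cite{CF} (Corollary \ref{open}). For seven of these groups, every left invariant solution is stable on every compact quotient (Corollary \ref{stable}).

The corresponding theorem for the Ricci flow is due to Guzhvina \cite{Gu}, and we share her strategy of comparing with the flow on the nilpotent group. In the Ricci flow $|\Rm|\diam^2$ tends to zero. For the Laplacian flow this is false (Remark \ref{sharp}), so we need an estimate in which no power of $t$, and not even a logarithm, is lost. It is proved in Section \ref{secODE}: along every left invariant solution on a nilpotent Lie group,
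$$
g(t)\le C\,(1+|\tau(0)|^2t)\,g(0),
$$
where $\tau$ is the torsion form and $C$ is universal (Theorem \ref{growth}). The proof uses the symplectic form obtained by contracting $\varphi$ with a central vector, a contact invariant, and the multiplicative ergodic theorem. In Section \ref{secPDE} we combine this bound with the theorem of Gromov and Ruh and with a maximum principle that is insensitive to collapsing.

\section{Preliminaries on closed $G_2$-structures and nilmanifolds}

All manifolds are connected. The letter $C$ denotes positive universal constants, which may change from line to line.

Let $\varphi$ be a closed $G_2$-structure, with torsion form $\tau=d^*\varphi$. Put $S=|\tau|^2$, and let $T$ be the skew-symmetric endomorphism corresponding to $\tau$. We use the following identities from \cite{Br,CI,LW1,La2}. The norm $|\nabla\varphi|$ is a constant multiple of $|\tau|$, and
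\begin{equation}\label{basic}
R=-\tfrac12S,\quad \tr T^2=-2S,\quad |T^2|^2=S^2,\quad d(\tau\wedge\tau\wedge\tau)=6\langle\Ric,T^2\rangle\vol,
\end{equation}
where $R$ is the scalar curvature. Moreover $\Delta_\varphi\varphi=d\tau$ is the derivative of $(e^{sh})^*\varphi$ at $s=0$, for the symmetric endomorphism
\begin{equation}\label{h}
h=-\Ric-\tfrac16S\,I-\tfrac12T^2,\qquad \tr h=\tfrac13S.
\end{equation}
Thus $\partial_tg=2h$ along the flow.

Suppose that $\varphi$ is left invariant on a nonabelian nilpotent Lie group, with Lie algebra $\frn$ and bracket $\mu$. Then $R=-\frac14|\mu|^2$, so $S=\frac12|\mu|^2>0$ and $|\Rm|+|h|\le CS$. Exact invariant forms of top degree vanish, because $\frn$ is unimodular. Hence $\langle\Ric,T^2\rangle=0$. Introduce the bounded, scale invariant quantity
$$
y=\frac{2|\Ric|^2}{S^2}-\frac14 .
$$
From \eqref{basic}, \eqref{h} and the variation formula $\dot R=-2\langle\Ric,h\rangle$ we get
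\begin{equation}\label{ODE}
|h|^2=|\Ric|^2-\frac{S^2}{18}=\Big(\frac y2+\frac5{72}\Big)S^2,\qquad
\frac{dS}{dt}=-2\Big(y+\frac1{12}\Big)S^2 .
\end{equation}

In the next statement a Lie algebra is given by $(de^1,\dots,de^7)$, and $ij$ stands for $e^i\wedge e^j$.

\begin{theorem}[\cite{CF}]\label{list}
A $7$-dimensional nilpotent Lie algebra has a closed $G_2$-structure if and only if it is the abelian algebra $\frn_1$ or is isomorphic to one of the following.
{\small
$$
\begin{array}{lll}
&\text{\rm structure equations}&\text{\rm weights}\\[2pt]
\frn_2&(0,0,0,0,12,13,0)&2,3,3,4,5,5,4\\
\frn_3&(0,0,0,12,13,23,0)&3,3,3,6,6,6,5\\
\frn_4&(0,0,12,0,0,13+24,15)&2,3,5,4,4,7,6\\
\frn_5&(0,0,12,0,0,13,14+25)&5,7,12,12,10,17,17\\
\frn_6&(0,0,0,12,13,14,15)&1,4,4,5,5,6,6\\
\frn_7&(0,0,0,12,13,14+23,15)&5,11,10,16,15,21,20\\
\frn_8&(0,0,12,13,23,15+24,16+34)&1,2,3,4,5,6,7\\
\frn_9&(0,0,12,13,23,15+24,16+34+25)&1,2,3,4,5,6,7\\
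\frn_{10}&(0,0,12,0,13+24,14,46+34+15+23)&1,2,3,2,4,3,5\\
\frn_{11}&(0,0,12,0,13,24+23,25+34+15+16-3\cdot26)&1,1,2,2,3,3,4\\
\frn_{12}&(0,0,0,12,23,-13,2(26-34-16+25))&1,1,1,2,2,2,3
\end{array}
$$}
\end{theorem}

We have added the last column, which lists the eigenvalues of a positive diagonal derivation. For $\frn_2,\dots,\frn_8$ it is proportional to the nilsoliton derivation in \cite{FFM}. Note that $e^7\wedge(de^7)^3\ne0$ for $\frn_9,\dots,\frn_{12}$, so these four algebras are contact.

The next lemma is an instance of a standard estimate for nilpotent metric Lie algebras (compare \cite{La1}).

\begin{lemma}\label{pinch}
Every closed $G_2$-structure on $\frn_2,\dots,\frn_7$ has $y\ge\frac14+\frac1{14}$. Every closed $G_2$-structure on $\frn_8$ has $y\ge\frac3{28}$.
\end{lemma}

\begin{proof}
Let $d_i$ be the weights. Apply the Gram--Schmidt process to the given basis in order of decreasing weight. In the resulting orthonormal basis, a structure constant $c_{ij}^k$ can be nonzero only if $d_k\ge d_i+d_j$. For $\Lambda=\operatorname{diag}(d_i)$ in this basis,
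$$
\langle\Ric,\Lambda\rangle=\tfrac14\sum(d_k-d_i-d_j)(c_{ij}^k)^2\ge0.
$$
With $\lambda=\tr\Lambda/\tr\Lambda^2$ we obtain $\langle\Ric,I-\lambda\Lambda\rangle\le R<0$. Hence $R^2\le q|\Ric|^2$, where $q=|I-\lambda\Lambda|^2=7-(\tr\Lambda)^2/\tr\Lambda^2$. This says that $y\ge\frac1{2q}-\frac14$. For $\frn_2,\dots,\frn_8$ the values of $q$ are $\frac12,\frac35,\frac45,\frac{11}{13},\frac45,\frac78,\frac75$.
\end{proof}

A nilmanifold $\Gamma\backslash N$ is a compact quotient of a simply connected nilpotent Lie group by a lattice. It has a flat connection $D$ whose parallel tensors are the left invariant ones. We call these tensors {\em invariant}. The torsion of $D$ is $-\mu$. We need the almost flat manifold theorem together with the estimate on the connection.

\begin{theorem}[Gromov \cite{Gr}, Ruh \cite{Ru}; see also \cite{CFG}]\label{GR}
There is an integer $w$ such that for every $\eta>0$ there is $\varepsilon>0$ with the following property. Let $(M^7,g)$ be compact, with diameter $d$ and $|\Rm|\,d^2\le\varepsilon$. Then $M$ has a normal covering of degree at most $w$ by a nilmanifold, the deck transformations preserve $D$, and $|D-\nabla^g|\le\eta/d$.
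\end{theorem}

Finally, let $A_s$, $s\in\R$, be a continuous cocycle with values in $GL(7,\R)$ over a flow on a compact metric space. We use two facts from ergodic theory.
\begin{enumerate}
\item[(E1)] (Oseledets; see \cite{Ar}.) At almost every point for an ergodic measure there is a splitting $\R^7=\bigoplus E_\chi$ such that $s^{-1}\log|A_sv|\to\chi$ as $s\to\pm\infty$ for $0\ne v\in E_\chi$. For any complete flag, the exponential growth rates on the successive quotients exist as $s\to+\infty$. They are the exponents $\chi$, counted with multiplicity.
\item[(E2)] (\cite{Sc,SS}.) If all exponents of all ergodic measures are negative, then there is $s_0>0$ such that $\|A_{s_0}\|\le\frac12$ at every point.
\end{enumerate}

\section{Metrics determined by left invariant solutions}\label{secODE}

In this section we bound the growth of the metric along left invariant solutions, with constants that depend neither on the Lie algebra nor on the initial form. We first find a flag on which the flow has a simple form.

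\begin{lemma}\label{flag}
Let $\omega$ be a closed nondegenerate $2$-form on a $6$-dimensional nilpotent Lie algebra $\frg$. There is a complete flag $0=F_0\subset F_1\subset\dots\subset F_6=\frg$ such that
$$
\omega(F_k,F_{6-k})=0,\qquad \beta(F_k,F_{7-k})=0\quad\text{for all }\beta\in d\frg^*.
$$
\end{lemma}

\begin{proof}
By unimodularity, $(\omega+\beta)^3=\omega^3$ for all $\beta\in d\frg^*$. Let $F_1$ be a central line and $F_5$ its $\omega$-orthogonal. Every $\beta$ vanishes on $F_1\times\frg$, so $\omega$ and $\beta$ induce forms on $\mathfrak m=F_5/F_1$. Contracting $(\omega+\beta)^3=\omega^3$ with $F_1$ gives $(\omega+\beta)^2=\omega^2$ on $\mathfrak m$.

Hence the forms induced by $d\frg^*$ span a subspace of $\Lambda^2\mathfrak m^*$ that is totally isotropic for the wedge product and orthogonal to $\omega$. The orthogonal complement of $\omega$ is $5$-dimensional and nondegenerate, so this subspace has dimension at most two. It is therefore spanned by two forms $\xi\wedge\zeta_1$ and $\xi\wedge\zeta_2$, possibly zero, and its elements annihilate a common line $F_2/F_1$.

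Let $F_4$ be the $\omega$-orthogonal of $F_2$. Contracting $(\omega+\beta)^2=\omega^2$ with $F_2/F_1$ shows that $\beta$ vanishes on $F_4\times F_4$. Any $F_3$ between $F_2$ and $F_4$ completes the flag.
\end{proof}

Given a complete flag and an inner product, an orthonormal basis is {\em adapted} if its initial segments span the subspaces of the flag.

\begin{lemma}\label{diag}
Let $\sigma(t)$ be a solution of the Laplacian flow on a nonabelian nilpotent Lie algebra $\frn$, and let $X\ne0$ be central. There is a complete flag in $\frn$, independent of $t$ and starting with $\R X$, with the following property. In an adapted orthonormal basis $e_0,\dots,e_6$ for $g(t)$, the diagonal entries of $h/S$ are
$$
-\tfrac16,\quad \tfrac1{12}+x_1,\ \dots,\ \tfrac1{12}+x_6,
$$
where
\begin{equation}\label{key}
x_{7-k}=-x_k,\qquad 4(x_1^2+x_2^2+x_3^2)\le y.
\end{equation}
\end{lemma}

\begin{proof}
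The form $\omega(t)=\iota_X\sigma(t)$ descends to a closed nondegenerate form on $\frg=\frn/\R X$. Its derivative is $-d\iota_X\tau\in d\frg^*$. As in \cite{PR}, we consider the identity $6|X|^2\vol=\omega\wedge\omega\wedge\sigma$. The right hand side has exact time derivative, so it is constant. Since $\tr h=S/3$, this gives $h(e_0,e_0)=-S/6$.

Take the flag of Lemma \ref{flag} for $\omega(0)$, and its preimage in $\frn$. For all $t$ we have $\omega(t)(F_k,F_{6-k})=0$, and the pairing induced by $\omega(t)$ between $F_k/F_{k-1}$ and $F_{7-k}/F_{6-k}$ is constant.

On $X^\perp\cong\frg$ we have $\omega=|X|\,g(J\cdot,\cdot)$, where $J$ is an orthogonal complex structure. Hence $JF_k=F_{6-k}^\perp$ and $Je_k=\pm e_{7-k}$. If $l_k(t)$ is the length of a fixed generator of $F_k/F_{k-1}$, it follows that $|X|\,l_k\,l_{7-k}$ is constant. Since $\frac{d}{dt}\log l_k=h(e_k,e_k)$, we obtain $x_{7-k}=-x_k$. Finally,
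$$
|h|^2/S^2\ge\tfrac1{36}+\tfrac6{144}+2(x_1^2+x_2^2+x_3^2),
$$
and \eqref{key} follows from \eqref{ODE}.
\end{proof}

In particular $y\ge0$, so $\frac16\le\frac d{dt}S^{-1}\le C$ by \eqref{ODE}. Since $|h|\le CS$, the solution is immortal, and with $S_0=S(0)$ we have
\begin{equation}\label{Sdecay}
\frac{S_0}{1+CS_0t}\le S(t)\le\frac{S_0}{1+S_0t/6}.
\end{equation}

The off-diagonal entries of $h$ are controlled by the following lemma.

\begin{lemma}\label{tri}
Let $g_s$, $s\ge0$, be a path of inner products on $\R^7$ with $|g_s'|_{g_s}\le B$. Fix a complete flag, and put $r_i=\frac12g_s'(e_i,e_i)$ for an adapted orthonormal basis. Suppose that $r_i\le0$, and that $r_i+r_j\le-b<0$ for $i\ne j$. Then $g_s\le C(B,b)\,g_0$ for all $s$.
\end{lemma}

\begin{proof}
The coordinates of a fixed vector in the moving basis solve a triangular linear system, with diagonal entries $r_i$ and other entries bounded by $B$. By Duhamel's formula, each entry of its fundamental matrix at time $s$ is bounded by a sum, over chains $i_0>\dots>i_n$, of integrals
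$$
B^n\int_{0\le s_1\le\dots\le s_n\le s}e^{f(\mathbf s)}\,d\mathbf s,\qquad
f(\mathbf s)=\sum_{k=0}^n\int_{s_k}^{s_{k+1}}r_{i_k},
$$
where $s_0=0$ and $s_{n+1}=s$. For $n=0$ the term is at most $1$. Let $n\ge1$, and let $\mathbf s^*$ maximize $f$. At times between $s_k$ and $s_k^*$, the integrands defining $f(\mathbf s)$ and $f(\mathbf s^*)$ have different indices. Therefore
$$
2f(\mathbf s)\le f(\mathbf s)+f(\mathbf s^*)\le-b\max_k|s_k-s_k^*|,
$$
and the integral is bounded independently of $s$.
\end{proof}

We now pass to the normalized bracket flow, following Lauret \cite{La2}. Let $\cK$ be the compact set of nilpotent Lie brackets $\mu$ on $\R^7$ for which $\varphi_0$ is closed and $S=1$. Up to scaling and isomorphism, it contains every closed $G_2$-structure on a nonabelian nilpotent Lie algebra. For $\mu\in\cK$, define $A_s\in GL(7,\R)$ by
$$
A_s'=\big(h-(y+\tfrac1{12})I\big)A_s,\qquad A_0=I,
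$$
where $h$ and $y$ are those of $\varphi_0$ for the bracket $\mu_s=A_s\mu(A_s^{-1}\cdot,A_s^{-1}\cdot)$. Let $\sigma(t)$ be the solution on $(\R^7,\mu)$ with $\sigma(0)=\varphi_0$, and put $ds=S\,dt$. By \eqref{h} and \eqref{ODE},
\begin{equation}\label{cocycle}
A_s^*\varphi_0=S^{3/2}\sigma(t),\qquad A_s^*g_{\varphi_0}=S(t)\,g(t).
\end{equation}
Thus $\mu\mapsto\mu_s$ is a flow on $\cK$, defined for all $s\in\R$, and $A_s$ is a continuous cocycle over it. Define a continuous function on $\cK$ by
$$
\pi(\mu)=\max\big\{|\theta\wedge(d_\mu\theta)^3|:\ \theta\in(\R^7)^*,\ |\theta|=1\big\}.
$$

\begin{proposition}\label{contact}
For $\mu\in\cK$ and $s\ge0$,
$$
\|A_s\|^2\le C\exp\Big(-\int_0^s\big(y-\tfrac14\big)\Big),\qquad
\pi(\mu_s)=\pi(\mu)\exp\Big(3\int_0^s\big(y-\tfrac14\big)\Big).
$$
\end{proposition}

\begin{proof}
Apply Lemma \ref{tri} to $g_s=\exp\big(\int_0^s(y-\frac14)\big)\,Sg$, with the flag of Lemma \ref{diag}. The rates are
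$$
r_0=-\tfrac38-\tfrac y2,\qquad r_k=x_k-\tfrac y2-\tfrac18\quad(1\le k\le6).
$$
By \eqref{key}, $r_k\le-2(x_k-\frac14)^2\le0$ and $r_k+r_{7-k}\le-\frac14$. If $l\ne0,k,7-k$, then
$$
r_k+r_l\le(x_k-4x_k^2)+(x_l-4x_l^2)-\tfrac14\le-\tfrac18.
$$
So the lemma applies with $b=\frac18$, and gives the first assertion.

Fix a central vector $X$ and a $1$-form $\theta_0$ with $\theta_0(X)=1$. Any $\theta$ differs from $\theta(X)\theta_0$ by a $1$-form on $\frn/\R X$, and this algebra is unimodular. Hence
$$
\theta\wedge(d\theta)^3=\theta(X)^4\,\theta_0\wedge(d\theta_0)^3.
$$
It follows that $\pi(\mu_s)$ is a constant multiple of $|A_sX|^4/\det A_s$. The logarithmic derivative of this quotient is
$$
4\big(-\tfrac14-y\big)-\big(\tfrac13-7y-\tfrac7{12}\big)=3\big(y-\tfrac14\big).\qedhere
$$
\end{proof}

This controls the cocycle where $\pi$ is bounded away from zero. It remains to study the compact invariant set $\cK_0=\{\pi=0\}$.

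\begin{proposition}\label{noncontact}
There is $s_0>0$ such that $\|A_{s_0}\|\le\frac12$ on $\cK_0$.
\end{proposition}

\begin{proof}
By (E2) it suffices to show that the exponents are negative at any point $\mu\in\cK_0$ where (E1) holds. The Lie algebra $\frn=(\R^7,\mu)$ is not contact, so it is one of $\frn_2,\dots,\frn_8$. For $\frn_2,\dots,\frn_7$, Lemma \ref{pinch} and Proposition \ref{contact} give $\|A_s\|^2\le Ce^{-s/14}$.

Let $\frn\cong\frn_8$. Since $\mu_s$ is bounded, $|A_s[u,v]|\le C|A_su||A_sv|$ for all $s\in\R$. Letting $s\to\pm\infty$ shows that $[E_\chi,E_{\chi'}]\subset E_{\chi+\chi'}$. So the Oseledets splitting is a grading of $\frn$. We give $E_\chi$ the weight $-\chi$, and must prove that all weights are positive.

The centre is a line $\R X$, hence it is homogeneous. By Lemma \ref{diag} its weight is $\frac14+\bar y$, where $\bar y$ is the time average of $y$. We have $\bar y>0$ by Lemma \ref{pinch}. By Lemma \ref{diag} and (E1), the six weights of
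$$
\frg=\frn/\R X\cong(0,0,12,13,23,15+24)
$$
are symmetric about $\bar y$.

Let $a,b$ be the weights of $\frg/[\frg,\frg]$. The next two quotients of the lower central series have weights $a+b$ and $2a+b$, $a+2b$. The bracket pairs the first and third quotients nondegenerately into the last one, which therefore has weight $2a+2b$. Write $a=\frac p2-u$ and $b=\frac p2+u$. The six weights add up to $7p=6\bar y$, so $p>0$. Their deviations from $\bar y$ are
$$
-\tfrac23p\pm u,\qquad-\tfrac16p,\qquad\tfrac13p\pm u,\qquad\tfrac56p.
$$
By symmetry the sum of their cubes vanishes. This sum is $\frac1{18}p^3-2pu^2$, so $|u|=p/6$. Thus $a,b>0$, and all weights are positive.
\end{proof}

\begin{theorem}\label{growth}
There are universal constants $C,\alpha>0$ with the following property. Every closed $G_2$-structure on a nilpotent Lie algebra $\frn$ generates an immortal solution of the Laplacian flow, which satisfies \eqref{Sdecay} and
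$$
g(t)\le C(1+S_0t)\,g(0).
$$
If $\frn$ is one of $\frn_2,\dots,\frn_8$, then $g(t)\le C(1+S_0t)^{1-\alpha}g(0)$.
\end{theorem}

\begin{proof}
If $\frn$ is abelian the solution is constant. Otherwise we may assume that the initial data lie in $\cK$. By Proposition \ref{noncontact} and compactness, there is $\pi_1>0$ such that $\|A_{s_0}\|\le\frac23$ on $\{\pi\le\pi_1\}$. So the cocycle is uniformly bounded along orbit segments contained in $\{\pi\le\pi_1\}$.

Consider any other orbit segment, and let $s_1\le s_2$ be the first and last times on it with $\pi\ge\pi_1$. The cocycle is uniformly bounded before $s_1$ and after $s_2$. From $s_1$ to $s_2$, Proposition \ref{contact} bounds the square of its norm by $C(\max_\cK\pi/\pi_1)^{1/3}$. Hence $\|A_s\|\le C$ on $\cK$ for all $s\ge0$, and the first estimate follows from \eqref{cocycle} and \eqref{Sdecay}.

The algebras $\frn_2,\dots,\frn_7$ have centres of dimension at least two, and $(de^7)^3=0$ on $\frn_8$. So their brackets lie in $\cK_0$, where $\|A_s\|$ decays exponentially. Since $s\ge C^{-1}\log(1+CS_0t)$, the second estimate follows.
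\end{proof}

\begin{remark}\label{sharp}
{\rm Linear growth does occur. The solution on $\frn_{12}$ found in \cite{FFM} is, in the basis used there,
$$
-e^{124}+e^{167}+f^6(e^{135}-e^{236})+e^{257}+e^{347}-e^{456},\qquad f^8=1+t/3.
$$
An orthonormal coframe is $fe^1,fe^2,f^4e^3,f^{-2}e^4,fe^5,fe^6,f^{-2}e^7$, so $g(t)(e_3,e_3)=1+t/3$. The closed form $e^3$ is rational for the structure equations of Theorem \ref{list}. On the corresponding nilmanifolds it defines a Riemannian submersion onto a circle of length comparable to $\sqrt t$. Hence $|\Rm|\diam^2$ does not tend to zero, however small it is initially.}
\end{remark}

\section{Laplacian flow}\label{secPDE}

We now drop the assumption of invariance. Until Theorem \ref{main}, $M=\Gamma\backslash N$ is a nilmanifold. In a left invariant frame, tensors on $M$ are vector valued functions and $D_i$ is differentiation along the $i$th vector of the frame. A bar denotes the mean with respect to Haar measure. The mean of $D_iu$ is zero for every $u$, so taking the mean commutes with $d$.

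We first fix the gauge, adapting the computation of Bryant and Xu \cite{BX} to the connection $D$. For a positive form $\varphi$, write $D_i\varphi=f_i\varphi+*(\alpha_i\wedge\varphi)+\gamma_i$ with $\gamma_i\in\Lambda^3_{27}$. Define a vector field $V$ by
$$
\iota_V\varphi=\tfrac73\,g^{ij}f_i\,\iota_{e_j}\varphi+6\,\pi_7(e^i\wedge\alpha_i),
$$
where $\pi_7$ is the projection onto $\Lambda^2_7=\{\iota_v\varphi\}$. It vanishes on invariant forms. Consider the equation
\begin{equation}\label{DT}
\partial_t\varphi=d\big(d_\varphi^*\varphi+\iota_V\varphi\big)-d_\varphi^*d\varphi .
\end{equation}

\begin{lemma}\label{gauge}
Equation \eqref{DT} has the form
\begin{equation}\label{DT2}
\partial_t\varphi=g^{ij}(\varphi)D_iD_j\varphi+Q(\varphi;D\varphi,\mu),
\end{equation}
where $Q$ is a universal homogeneous quadratic polynomial in $(D\varphi,\mu)$ with coefficients smooth in $\varphi$. A solution that is closed initially stays closed, and its pull-back by the flow of $-V$ solves the Laplacian flow.
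\end{lemma}

\begin{proof}
Principal symbols may be computed on flat space. For a variation $u=f\varphi+*(\alpha\wedge\varphi)+\gamma$, the variation of $*_\varphi\varphi$ is $*\big(-u+\frac73f\varphi+2*(\alpha\wedge\varphi)\big)$; see \cite{Br}. Also
$$
d^*(f\varphi)=-\iota_{\nabla f}\varphi,\qquad d^**(\alpha\wedge\varphi)=-*(d\alpha\wedge\varphi)=d\alpha-3\pi_7d\alpha .
$$
So the variation of $d_\varphi^*\varphi+\iota_V\varphi$ is $-d^*u+2d\alpha$, and that of the right hand side of \eqref{DT} is $-(dd^*+d^*d)u$. Since $[D_i,D_j]=c_{ij}^kD_k$, this proves \eqref{DT2}.

The closed form $d\varphi$ satisfies $\partial_t\,d\varphi=-\Delta_{g(t)}d\varphi$, so it remains zero if it is zero initially. Then \eqref{DT} reads $\partial_t\varphi=\Delta_\varphi\varphi+\mathcal L_V\varphi$.
\end{proof}

Equation \eqref{DT2} is strictly parabolic. A solution continues as long as it stays uniformly positive and bounded in $C^2$. The next lemma shows that $D\varphi$ contracts over a time that is long compared with the square of the diameter.

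\begin{lemma}\label{step}
There are universal constants $L\ge1$ and $\eta_1>0$ with the following property. Let $\varphi(t_0)$ be closed with positive mean $\bar\varphi(t_0)$, and measure everything with the metric of $\bar\varphi(t_0)$. Suppose that, for some $\ell>0$,
$$
\diam M\le\ell/L,\qquad \ell|\mu|\le\eta_1,\qquad m:=\ell\max|D\varphi(t_0)|\le\eta_1 .
$$
Let $\sigma(t)$ be the invariant solution with $\sigma(t_0)=\bar\varphi(t_0)$. Then the solution of \eqref{DT} exists on $[t_0,t_0+3\ell^2]$, and on this interval
\begin{gather}
\ell|D\varphi|+\ell\sqrt{t-t_0}\,|D^2\varphi|+|\varphi-\sigma|\le Cm,\qquad |\sigma(t)-\sigma(t_0)|\le C\ell^2|\mu|^2,\label{step1}\\
\ell\max|D\varphi(t_0+\ell^2)|\le m/8.\label{step2}
\end{gather}
\end{lemma}

\begin{proof}
By scaling, assume $\ell=1$ and $t_0=0$. Put $p=D\varphi$ and $\mathcal P=\partial_t-g^{ij}(\varphi)D_iD_j$. Suppose that $|p|\le1$ and that $\varphi$ lies in a fixed small neighbourhood of $\bar\varphi(0)$. Differentiating \eqref{DT2} gives
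$$
|\mathcal Pp|\le C(|Dp|+|p|),\qquad |\mathcal P(Dp)|\le C(|D^2p|+|Dp|^2+|Dp|+|p|).
$$
Consequently
$$
\mathcal P|p|^2\le-|Dp|^2+C|p|^2,\qquad \mathcal P|Dp|^2\le C(|Dp|^3+|Dp|^2+|p|^2).
$$
Let $G=t|Dp|^2+B|p|^2$ with $B\ge1$. While $G\le1$ and $t\le3$ we have $t|Dp|\le2$. So $\mathcal PG\le CG$ for a suitable universal $B$, and the maximum principle gives $G\le Cm^2$. This constant does not depend on $L\ge1$.

It follows that $|\varphi-\bar\varphi|\le\diam M\cdot\max|p|\le Cm$. Take the mean of \eqref{DT2} and integrate the second order term by parts. The mean $\bar\varphi$ is closed, and $Q(\bar\varphi;0,\mu)=\Delta_{\bar\varphi}\bar\varphi$, so
$$
\big|\partial_t\bar\varphi-\Delta_{\bar\varphi}\bar\varphi\big|\le Cm.
$$
The map $\sigma\mapsto Q(\sigma;0,\mu)$ and its derivative are bounded by $C|\mu|^2$ near $\bar\varphi(0)$. Gronwall's inequality now gives \eqref{step1}. For small $\eta_1$ these bounds improve all the provisional assumptions. Hence the solution exists and satisfies them on $[0,3]$.

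Finally, $p$ has mean zero. So at time $1$ we have $|p|\le\diam M\cdot\max|Dp|\le Cm/L$, and \eqref{step2} holds for $L$ large.
\end{proof}

Theorem \ref{growth} allows us to repeat this step indefinitely.

\begin{proposition}\label{iterate}
There is a universal $\eta_0>0$ with the following property. Let $\varphi$ be a closed $G_2$-structure on a nilmanifold $M$. Suppose that, in the metric $g_\varphi$,
$$
\diam M\le d,\qquad |\mu|+|D\varphi|\le\eta/d,\qquad 0<\eta\le\eta_0.
$$
Then the solution of \eqref{DT} is immortal, and there is an invariant solution $\sigma(t)$ of the Laplacian flow such that
\begin{equation}\label{conv}
|\varphi(t)-\sigma(t)|_{\sigma(t)}\le C\eta\,\big(1+\eta^2t/d^2\big)^{-1/(C\eta^2)}.
\end{equation}
Moreover $|\Rm|\le C/t$ for $t>0$, and $|\Rm|\diam^2\le C\eta$ for $t\ge d^2$. For every $j\ge1$, the quantity $t^{j/2}\max|D^j\varphi|_{\sigma(t)}$ tends to zero.
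\end{proposition}

\begin{proof}
Give the set of positive elements of $\Lambda^3\frn^*$ the complete Riemannian metric whose norm at $\sigma$ is $|\cdot|_\sigma$. Integrating $D\varphi$ along minimizing geodesics of $M$ shows that the values of $\varphi$ lie in a ball of radius $C\eta$. So $\bar\varphi(0)$ is positive, and is within $C\eta$ of these values.

Put $K=\eta^2/d^2$. By Theorem \ref{growth} there is a universal $C_1$ such that every invariant solution starting within distance $1$ of $\bar\varphi(0)$ satisfies
\begin{equation}\label{apriori}
S(t)\le\frac{C_1K}{1+Kt},\qquad \diam(M,g(t))^2\le C_1d^2(1+Kt).
\end{equation}
Define
$$
t_0=0,\qquad \ell_k^2=L^2C_1d^2(1+Kt_k),\qquad t_{k+1}=t_k+\ell_k^2.
$$
Then $1+Kt_k=(1+\kappa)^k$, where $\kappa=L^2C_1\eta^2$ is small. Let $\sigma_k$ be the invariant solution with $\sigma_k(t_k)=\bar\varphi(t_k)$. Let $m_k=\ell_k\max|D\varphi(t_k)|$, measured with $\bar\varphi(t_k)$. Thus $m_0\le C\eta$.

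We prove by induction that $\varphi$ exists up to $t_k$, that $m_k\le4^{-k}m_0$, and that $\sigma_k$ extends back to time $0$ with $\dist(\sigma_k(0),\bar\varphi(0))\le1$. Assume this up to the index $k$. Then $\sigma_k$ satisfies \eqref{apriori}. At time $t_k$ this gives $\diam M\le\ell_k/L$ and $\ell_k|\mu|\le C\eta$, so Lemma \ref{step} applies. From $t_k$ to $t_{k+1}$ the mean metric and the scale $\ell_k$ change by factors close to $1$. Hence $m_{k+1}\le m_k/4$, and
$$
\dist\big(\sigma_{k+1}(t_{k+1}),\sigma_k(t_{k+1})\big)\le Cm_k .
$$

The vector field $\sigma\mapsto Q(\sigma;0,\mu)$ has covariant derivative bounded by $C|\mu|_\sigma^2$. Within distance $1$ of $\sigma_k(t)$, for $t\in[t_j,t_{j+1}]$, this bound is at most $C\eta^2/\ell_j^2$ by \eqref{apriori}. So the distance between $\sigma_{k+1}$ and $\sigma_k$ at most doubles when we go backwards across one such interval. It follows that $\sigma_{k+1}$ extends back to time $0$, and that
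\begin{equation}\label{shadow}
\dist\big(\sigma_{k+1}(t),\sigma_k(t)\big)\le C\,2^{k-j}m_k\le C\eta\,2^{-k-j},\qquad t\in[t_j,t_{j+1}],\ j\le k.
\end{equation}
The constant is independent of $k$. Summing \eqref{shadow} at $t=0$ over the indices up to $k$ gives $\dist(\sigma_{k+1}(0),\bar\varphi(0))\le C\eta\le1$. This completes the induction. Since $t_k\to\infty$, the solution is immortal.

By \eqref{shadow}, the $\sigma_k$ converge to an invariant solution $\sigma$, which satisfies \eqref{apriori}. On $[t_k,t_{k+1}]$ we have $\dist(\sigma,\sigma_k)\le C\eta4^{-k}$, and hence $|\varphi-\sigma|\le C\eta4^{-k}$ by \eqref{step1}. Since $4^{-k}\le4(1+Kt)^{-1/\kappa}$ on this interval, we obtain \eqref{conv}.

For the curvature we use $|\Rm|\le C(|D^2\varphi|+|D\varphi|^2+|\mu|^2)$. The interval $[t_{k+1},t_{k+2}]$ is contained in $[t_k+\ell_k^2,t_k+3\ell_k^2]$. On it, \eqref{step1} and \eqref{apriori} give
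$$
|\Rm|\le\frac{C\eta4^{-k}}{\ell_k^2}+\frac{CK}{1+Kt},\qquad \diam^2\le C\ell_k^2,\qquad t\le C(k+1)\ell_k^2 .
$$
On $(0,t_1]$ they give $|\Rm|\le C\eta/(d\sqrt t)$ and $\diam\le Cd$, and $t_1\le Cd^2$. Both curvature estimates follow.

Finally, since $\ell_k|\mu|\le1$, the group $N$ has bounded geometry at scale $\ell_k$. Interior parabolic estimates for $D\varphi$ on $N$ give $\ell_k^j|D^j\varphi|\le C_jm_k$ on $[t_{k+1},t_{k+2}]$. There $t\le C\ell_k^2/\kappa$, which proves the last assertion.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
For every $A\ge1$ there is $\varepsilon(A)>0$ with the following property. Let $\varphi$ be a closed $G_2$-structure on a compact $7$-manifold $M$ of diameter $d$, and suppose that
$$
\max|\Rm(g_\varphi)|\cdot d^2\le\varepsilon(A).
$$
Then the Laplacian flow $\varphi(t)$ of $\varphi$ exists for all $t\ge0$, and the following hold.
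\begin{enumerate}
\item[(i)] We have $|\Rm|\le C/t$ for $t>0$, with $C$ universal, and $|\Rm|\diam^2\le1/A$ for $t\ge d^2$.
\item[(ii)] The manifold $M$ is finitely covered by a nilmanifold $\Gamma\backslash N$ whose Lie algebra is one of $\frn_1,\dots,\frn_{12}$. There are a left invariant solution $\sigma(t)$ on $N$, which descends to $M$, and diffeomorphisms $f_t$ of $M$ with $f_0=\mathrm{id}$, such that
$$
|f_t^*\varphi(t)-\sigma(t)|_{\sigma(t)}\le(1+t/d^2)^{-A}.
$$
\item[(iii)] If $N$ is abelian, then $f_t^*\varphi(t)$ converges smoothly to a flat torsion-free $G_2$-structure. Otherwise $-C/t\le R\le-1/(Ct)$ everywhere on $M$ for large $t$, and the volume of $M$ tends to infinity.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\eta\le\eta_0$, to be chosen in terms of $A$. For small $\varepsilon$, Theorem \ref{GR} gives a covering nilmanifold of diameter at most $d'=2wd$, with $|D-\nabla|$ as small as we like compared with $1/d$. We have $|\mu|\le C|D-\nabla|$ and $|D\varphi|\le C(|R|^{1/2}+|D-\nabla|)$. So for small $\varepsilon$ the hypotheses of Proposition \ref{iterate} hold on the covering, with $d'$ in place of $d$.

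The deck transformations preserve $D$ and $\varphi$. They therefore preserve the solution of \eqref{DT}, its mean, the vector field $V$ and the limit $\sigma$, and all of these descend to $M$. By Lemma \ref{gauge} and uniqueness \cite{BX,LW1}, the Laplacian flow of $\varphi$ is immortal and agrees with the solution of \eqref{DT} up to diffeomorphisms $f_t$. Since $\sigma(0)$ is closed and positive, the Lie algebra of $N$ occurs in Theorem \ref{list}.

For small $\eta$, part (i) follows from Proposition \ref{iterate} when $t\ge d'^2$. For $d^2\le t\le d'^2$ it follows from the estimate on $(0,t_1]$ in its proof.

For (ii), put $x=t/d'^2$ and $b=1/(CA)$, where $C\ge1$ is the constant in \eqref{conv}. The function $a\mapsto a^{-1}\log(1+ax)$ is decreasing. So, if $\eta^2\le b$, the right hand side of \eqref{conv} is at most $C\eta(1+bx)^{-A}$. For $\eta$ small in terms of $A$ this is at most $(1+t/d^2)^{-A}$.

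If $N$ is abelian, then $\sigma$ is constant and flat, and the convergence is smooth by Proposition \ref{iterate}. Otherwise $1/(Ct)\le S(\sigma(t))\le6/t$ for large $t$, by \eqref{Sdecay}. Since $|f_t^*\varphi-\sigma|\to0$ and $\sqrt t\,|D(f_t^*\varphi)|\to0$, the same bounds hold for $S(\varphi(t))$ with other constants. Now (iii) follows from $R=-S/2$ and $\partial_t\vol=\frac13S\vol$.
\end{proof}

In the following corollaries, $\varepsilon=\varepsilon(1)$.

\begin{corollary}\label{open}
A $7$-dimensional nilmanifold carries a closed $G_2$-structure with $|\Rm|\diam^2<\varepsilon$ if and only if its Lie algebra is one of $\frn_1,\dots,\frn_{12}$. For $\frn_2,\dots,\frn_{12}$, the nilmanifold has no torsion-free $G_2$-structure, and it has a nonempty open set of closed $G_2$-structures whose Laplacian flow is immortal with $|\Rm|\le C/t$.
\end{corollary}

\begin{proof}
Necessity follows from Theorem \ref{main}(ii), since commensurable lattices determine the same Lie algebra. Conversely, let $\sigma$ be an invariant closed $G_2$-structure and $\Lambda$ a positive derivation as in Theorem \ref{list}. The forms $(e^{-r\Lambda})^*\sigma$ are closed and have the same $|\Rm|$ as $\sigma$. The diameter of the nilmanifold in their metrics tends to zero as $r\to\infty$. The condition $|\Rm|\diam^2<\varepsilon$ is open.

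Finally, a compact Ricci-flat manifold has virtually abelian fundamental group, by the Cheeger--Gromoll splitting theorem. A lattice in a nonabelian $N$ is not virtually abelian.
\end{proof}

\begin{corollary}\label{stable}
Let $M$ be a nilmanifold whose Lie algebra is one of $\frn_2,\dots,\frn_8$, and let $\sigma$ be any invariant closed $G_2$-structure on $M$. Then every closed $G_2$-structure sufficiently close to $\sigma$ in the $C^\infty$ topology generates an immortal solution. After a translation in time, this solution satisfies the conclusions of Theorem \ref{main}.
\end{corollary}

\begin{proof}
By Theorem \ref{growth}, along the flow of $\sigma$ we have $|\Rm|\diam^2=O(t^{-\alpha})$. So this quantity is less than $\varepsilon$ at some time $t_*$. Solutions of the strictly parabolic equation \eqref{DT} depend continuously on their initial data. Hence nearby solutions exist up to $t_*$ and satisfy the same inequality there. Apply Theorem \ref{main} at time $t_*$.
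\end{proof}

\begin{remark}
{\rm Corollary \ref{stable} covers every compact quotient of the solutions on $\frn_2$, $\frn_4$ and $\frn_6$ in \cite{FFM}. Theorem \ref{main} covers the quotients of the solution on $\frn_{12}$ that have small diameter. We do not know whether this last solution is stable when the circle in Remark \ref{sharp} is long. We also make no claim here about convergence of the invariant solution $\sigma(t)$ to a soliton after rescaling.}
\end{remark}

\end{document}
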